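\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{ntn}[thm]{Notation}
\newtheorem{rmd}[thm]{Reminder}
\newtheorem{disc}[thm]{Discussion}
\theoremstyle{remark}
\newtheorem*{note}{Note}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ord}{ord}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\C{\mathbb C}
\def\K{\mathbb K}
\def\PP{\mathbb P}
\def\TT{\mathbb T}
\def\HH{\mathbb H}
\def\nn{\mathbb N_0}
\def\fb{{\mathfrak b}}
\def\fc{{\mathfrak c}}
\def\fm{{\mathfrak m}}
\def\fn{{\mathfrak n}}
\def\fp{{\mathfrak p}}
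\def\dd{{\mathrm d}}
\def\one{{\mathbf 1}}
\def\lra{\longrightarrow}
\renewcommand{\labelenumi}{{\rm(\roman{enumi})}}

\begin{document}

\title{Lyubeznik numbers, linear algebra and polynomial space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that each Lyubeznik number of a local ring of an affine algebra, over a field of any characteristic, is determined by the ranks of a few explicit matrices. For $r$ equations of degree at most $d$ in $n$ variables, this gives a deterministic algorithm which uses $(nrd)^{O(n)}$ field operations in characteristic $0$, and $p^{1/2}(\log p)^{O(1)}(nrd)^{O(n)}$ in characteristic $p$. Over the rational numbers, and over each finite field, we prove that the problem is PSPACE-complete. The case of characteristic $0$ rests on a proof of Dimca's conjectured bound for the pole order of a primitive of an exact rational form. That bound also shows that the Betti numbers of an arbitrary complex projective variety can be calculated in singly exponential time.
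\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{\bf Introduction}

The purpose of this paper is to reduce the calculation of Lyubeznik numbers, in every characteristic, to linear algebra of singly exponential size, and to determine the complexity class of the problem.

Let $A=S/\fb$, where $(S,\fn)$ is an $n$-dimensional regular local ring containing a field. The Bass numbers
\[
\lambda_{i,j}(A):=\mu^i\big(\fn,H^{n-j}_{\fb}(S)\big)
\]
are finite, by work of C. Huneke and R. Y. Sharp \cite{HS} and of G. Lyubeznik \cite{Lyu}, and Lyubeznik proved that they are invariants of $A$. They are the \emph{Lyubeznik numbers} of $A$. They vanish unless $i\le j\le\dim A$, and the one with $i=j=\dim A$ is non-zero.

For local rings of affine algebras, U. Walther \cite{Wal} gave an algorithm for these numbers in characteristic $0$, based on Gr\"obner bases in the Weyl algebra. In prime characteristic, M. Katzman and W. Zhang \cite{KZ} showed how to decide whether they vanish, and Katzman and Sharp \cite{KS} gave an algorithm which calculates them. The latter finds roots of $F$-modules, a filter-regular sequence and the stable values of several chains of colon modules, and no bound for its cost is given. All these methods depend on Gr\"obner bases or syzygies, for which the general degree bounds are doubly exponential \cite{MM}. We know of no earlier singly exponential algorithm in any characteristic.

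Suppose that $A$ is the localization, at any prime ideal, of an algebra defined over a field by $r$ polynomials of degree at most $d$ in $n$ variables, where $d\ge2$. Our main result, Theorem \ref{main}, is that all the $\lambda_{i,j}(A)$ can be calculated deterministically with
\[
(nrd)^{O(n)}\quad\mbox{or}\quad p^{1/2}(\log p)^{O(1)}(nrd)^{O(n)}
\]
operations in the residue field of $A$, according as the characteristic is $0$ or $p$. No Gr\"obner basis, factorization, generic choice or $p$th root is needed. Theorem \ref{pspace} shows that, over $\Q$ and over finite fields, polynomial space suffices, even if $p$ is written in binary. It also shows that this is the exact complexity class: already the question whether $\lambda_{2,2}(A)=1$ for a two-dimensional ring $A$ is PSPACE-hard.

The method is to apply to a \v Cech double complex an \emph{exact} functor which has finite-dimensional values and which counts copies of the injective envelope of the residue field. Section \ref{prep} explains why such a functor is enough. In Section \ref{charp} we obtain one in characteristic $p$ by inverting the Cartier operator. The closest earlier result is Zhang's description \cite[Theorem 1.2]{Z11} of the Lyubeznik numbers of a graded ring as stable ranks of Frobenius on double Ext modules. The degree estimate that we use goes back to G. W. Anderson \cite{And}, and is also exploited in \cite{KZ}; the factor $p^{1/2}$ comes from a recurrence of D. Harvey \cite{Har}.

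In characteristic $0$ we use, in Section \ref{char0}, twisted de Rham cohomology on a torus. Its exactness is an instance of the generic vanishing of O. Gabber and F. Loeser \cite{GL}. The difficulty is to make it effective. For the complement of a hypersurface in $\PP^n$, P. Deligne and A. Dimca \cite{DD} bounded the pole orders needed to \emph{generate} the cohomology. For the \emph{relations}, Dimca \cite{Dim} obtained a bound which depends on the hypersurface, and conjectured one which depends only on $n$; see P. Lairez \cite{Lai}. In Section \ref{pole} we prove the conjectured bound: an exact $n$-form with a pole of order $a$ has a primitive with a pole of order at most $a+n-1$.

The final Section \ref{Lnos} contains the algorithm and its analysis. There we also obtain singly exponential time and polynomial space bounds for the Betti numbers of any complex projective variety. P. Scheiblechner proved such bounds for smooth varieties \cite{S12}, and showed that the general problem is PSPACE-hard \cite{S07}.

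Our results concern the worst case. The algorithm has not been implemented, and we make no claim that it is faster than that of \cite{KS} on small examples.

\section{\bf Preparatory results about \v Cech complexes}
\label{prep}

\begin{ntn}\label{ntn}
Throughout, $\K$ is a field, $R:=\K[X_1,\ldots,X_n]$ with $n\ge1$, $\fm:=(X_1,\ldots,X_n)$ and $E:=H^n_{\fm}(R)$. Let $f_1,\ldots,f_r\in\fm$ be non-zero polynomials of degree at most $d$, where $r\ge1$ and $d\ge2$. Put $\fc:=(f_1,\ldots,f_r)$ and $A:=R_{\fm}/\fc R_{\fm}$. We write $\nn$ for the set of non-negative integers and $\one$ for $(1,\ldots,1)$. An \emph{operation} in a field is an arithmetic operation or a test for zero. All implied constants are absolute.

The degree of a rational function is the degree of its numerator minus that of its denominator. For $0\ne g\in R$, $a\in\nn$ and $b\in\Z$, set
\[
R_g[a,b]:=\{\phi\in g^{-a}R:\deg\phi\le b\}.
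\]
This space has the basis $\{X^\alpha/g^a:|\alpha|\le a\deg g+b\}$, which we use whenever we form matrices. If $g$ divides $g'$, then $R_g[a,b]\subseteq R_{g'}[a,b]$.
\end{ntn}

\begin{rmd}\label{inj}
If $\fb$ is a proper ideal of an $m$-dimensional regular local ring $(S,\fn)$ containing a field, then
\[
H^i_{\fn}\big(H^{m-j}_{\fb}(S)\big)\cong H^m_{\fn}(S)^{\lambda_{i,j}(S/\fb)}:
\]
see \cite[Corollary 3.7]{HS} and \cite[Lemma 1.4 and Theorem 3.4]{Lyu}. In particular, $H^i_{\fm}(H^{n-j}_{\fc}(R))\cong E^{\lambda_{i,j}(A)}$. By flat base change, $\lambda_{i,j}(A)$ is unchanged by an extension of $\K$.
\end{rmd}

The next lemma shows that nothing is lost by working at the origin.

\begin{lem}\label{point}
Let $\fb\subseteq\fp$ be ideals of $R$ with $\fp$ prime, and let $c:=\dim R/\fp$. Let $\xi_k$ be the image of $X_k$ in the residue field $\mathbb L$ of $R_{\fp}$, and let $(S,\fn)$ be the localization of $\mathbb L[X_1,\ldots,X_n]$ at $(X_1-\xi_1,\ldots,X_n-\xi_n)$. Then
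\[
\lambda_{i,j}(R_{\fp}/\fb R_{\fp})=\lambda_{i+c,j+c}(S/\fb S).
\]
\end{lem}

\begin{proof}
The map $R_{\fp}\lra S$ is flat and local, so that $H^k_{\fp S}(S)=0$ for $k\ne n-c$. Put $G:=H^{n-c}_{\fp S}(S)$. Then $H^l_{\fn}(G)\cong H^{l+n-c}_{\fn}(S)$, which vanishes unless $l=c$. Let $M:=H^{n-c-j}_{\fb S}(S)$. By \ref{inj} and flat base change, $H^k_{\fp S}(M)$ is a direct sum of $\lambda_{k,j}(R_{\fp}/\fb R_{\fp})$ copies of $G$. The spectral sequence $H^l_{\fn}(H^k_{\fp S}(M))\Rightarrow H^{l+k}_{\fn}(M)$ is therefore concentrated in the column $l=c$. Hence $H^{i+c}_{\fn}(M)$ is a direct sum of $\lambda_{i,j}(R_{\fp}/\fb R_{\fp})$ copies of $H^n_{\fn}(S)$. Now use \ref{inj} again.
\end{proof}

\begin{ntn}\label{cech}
An \emph{elementary module} is a finite direct sum $\bigoplus_uR_{g_u}$, with specified non-zero $g_u\in R$. An \emph{elementary map} $\bigoplus_uR_{g_u}\lra\bigoplus_vR_{g'_v}$ is one whose non-zero components are, up to sign, inclusions $R_{g_u}\subseteq R_{g'_v}$ with $g_u$ dividing $g'_v$.

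For $I\subseteq\{1,\ldots,n\}$ and $T\subseteq\{1,\ldots,r\}$, write $X_I:=\prod_{k\in I}X_k$ and $f_T:=\prod_{t\in T}f_t$. The tensor product of the \v Cech complexes on the $X_k$ and on the $f_t$ has terms
\[
C^{a,b}:=\bigoplus_{|I|=a,\ |T|=b}R_{X_If_T}\qquad(a,b\in\Z)
\]
and commuting differentials $\delta^{a,b}:C^{a,b}\lra C^{a+1,b}$ and $\varepsilon^{a,b}:C^{a,b}\lra C^{a,b+1}$. These are elementary maps, and so is
\[
\Theta^{a,b}:C^{a,b}\oplus C^{a+1,b-1}\lra C^{a,b+1}\oplus C^{a+1,b},\qquad(u,v)\longmapsto(\varepsilon u,\ \delta u+\varepsilon v).
\]
\end{ntn}

\begin{defi}\label{count}
Let $\mathcal C$ be an Abelian category of $R$-modules with additional structure, in which finite sums, kernels and cokernels are those of the underlying modules, and which contains the elementary modules and maps. A \emph{counting functor of weight $w\ge1$} is an exact functor $\Phi$ from $\mathcal C$ to $\K$-vector spaces such that
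\begin{enumerate}
\item $\dim\Phi(R_g)<\infty$ for all $0\ne g\in R$, and
\item $\dim\Phi(M)=w\lambda$ whenever the $R$-module underlying $M$ is isomorphic to $E^\lambda$, where $\lambda\in\nn$.
\end{enumerate}
For an elementary map $\varphi$, we write $\rho(\varphi):=\rank\Phi(\varphi)$.
\end{defi}

\begin{prop}\label{five}
If $\Phi$ is a counting functor of weight $w$, and $b:=n-j$, then
\[
w\lambda_{i,j}(A)=\rho(\Id_{C^{i,b}})+\rho(\varepsilon^{i+1,b-1})+\rho(\varepsilon^{i-1,b})-\rho(\Theta^{i,b})-\rho(\Theta^{i-1,b}).
\]
\end{prop}

\begin{proof}
Take cohomology in $C^{\bullet,\bullet}$ first for $\varepsilon$ and then for $\delta$. As localization is exact, the result in position $(i,b)$ is an object of $\mathcal C$ with underlying module $H^i_{\fm}(H^b_{\fc}(R))$. Let $H^a$ be the $\varepsilon$-cohomology of $\Phi(C^{a,\bullet})$ in degree $b$, and let $\overline\delta{}^a:H^a\lra H^{a+1}$ be the map induced by $\delta$. By \ref{inj} and the exactness of $\Phi$,
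\[
w\lambda_{i,j}(A)=\dim H^i-\rank\overline\delta{}^i-\rank\overline\delta{}^{i-1}.
\]
Here $\dim H^i=\rho(\Id_{C^{i,b}})-\rho(\varepsilon^{i,b})-\rho(\varepsilon^{i,b-1})$. The image of $\Phi(\Theta^{a,b})$ projects onto $\Ima\Phi(\varepsilon^{a,b})$, with kernel
$\Phi(\delta)\big(\Ker\Phi(\varepsilon^{a,b})\big)+\Ima\Phi(\varepsilon^{a+1,b-1})$. Therefore
\begin{equation}\label{induced}
\rank\overline\delta{}^a=\rho(\Theta^{a,b})-\rho(\varepsilon^{a,b})-\rho(\varepsilon^{a+1,b-1}).
\end{equation}
Substitution gives the formula.
\end{proof}

\section{\bf A counting functor in prime characteristic}
\label{charp}

In this section, $\K$ has characteristic $p>0$. In \ref{cartier}--\ref{phip} we assume that $\K$ is perfect.

\begin{rmd}\label{cartier}
Let $P:=\{0,\ldots,p-1\}^n$. Every $\phi\in R_g$ can be written uniquely as $\sum_{\alpha\in P}\phi_\alpha^pX^\alpha$ with $\phi_\alpha\in R_g$. The \emph{Cartier operator} is given by $\kappa(\phi):=\phi_{(p-1)\one}$. It is additive, commutes with elementary maps, and satisfies
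\[
\kappa(\psi^p\phi)=\psi\kappa(\phi)\quad(\psi\in R_g),\qquad\kappa(X^\alpha\phi)=\phi_{(p-1)\one-\alpha}\quad(\alpha\in P).
\]
\end{rmd}

\begin{ntn}\label{catp}
Let $\mathcal C$ be the category of $R$-modules $M$ with an additive map $\kappa:M\lra M$ such that $\kappa(h^px)=h\kappa(x)$ for $h\in R$ and $x\in M$, and such that
\begin{equation}\label{unit}
M\lra M^P,\qquad x\longmapsto\big(\kappa(X^\alpha x)\big)_{\alpha\in P},
\end{equation}
is bijective. (These are Cartier modules in the sense of \cite{BB}.) Morphisms are $R$-homomorphisms which commute with $\kappa$. Bijectivity of \eqref{unit} passes to kernels and cokernels by the Five Lemma. In view of \ref{cartier}, $\mathcal C$ is a category of the kind required in \ref{count}.

For any $\K$-vector space $M$ with a $p^{-1}$-linear endomorphism $\kappa$, put
\[
\Phi(M):=\varinjlim\big(M\stackrel{\kappa}{\lra}M\stackrel{\kappa}{\lra}M\lra\cdots\big),
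\]
where $c\in\K$ acts on the $e$th term ($e\in\nn$) as $c^{1/p^e}$. This functor is exact.

Call a subspace $V\subseteq M$ a \emph{nucleus} if it has finite dimension $N$, if $\kappa(V)\subseteq V$, and if each element of $M$ is sent into $V$ by some power of $\kappa$. In that case $\Phi(V)=\Phi(M)$. By Fitting's Lemma, $V$ is the direct sum of $V\cap\Ker\kappa^N$ and a subspace on which $\kappa$ is bijective. Hence the natural map $V\lra\Phi(M)$ from the $0$th term is surjective, with kernel $V\cap\Ker\kappa^N$.

For an elementary module $M=\bigoplus_uR_{g_u}$, set $V(M):=\bigoplus_uR_{g_u}[1,-n]$. Let $B(M)$ be the block diagonal matrix whose $u$th block has, in position $(\beta,\alpha)$, the coefficient of $X^{p\beta+(p-1)\one-\alpha}$ in $g_u^{p-1}$, where $|\alpha|,|\beta|\le\deg g_u-n$. For a matrix or vector $B$, we write $B^{[q]}$ for the result of raising each entry to the $q$th power.
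\end{ntn}

\begin{thm}\label{phip}
The functor $\Phi$ is a counting functor of weight $1$ on $\mathcal C$. Let $\varphi:M\lra M'$ be an elementary map, let $J$ be the matrix of its restriction $V(M)\lra V(M')$, and put $B:=B(M')$ and $N:=\dim V(M')$. Then
\begin{equation}\label{rankp}
\rho(\varphi)=\rank\big(B^{[p^{N-1}]}\cdots B^{[p]}BJ\big).
\end{equation}
\end{thm}

\begin{proof}
Suppose that an object $G$ of $\mathcal C$ has underlying module $E^\lambda$. Its socle $V:=(0:_G\fm)$ has dimension $\lambda$. The identity $X_k\kappa^e(x)=\kappa^e(X_k^{p^e}x)$ shows that $V$ is a nucleus. If $x\in V$ and $\kappa(x)=0$, then $\kappa(X^\alpha x)=0$ for all $\alpha\in P$, and so $x=0$ by \eqref{unit}. Thus $\Phi(G)\cong V$.

Next consider $R_g$. For $h\in R$ we have $\kappa(h/g^{pa})=\kappa(h)/g^a$ and $\deg\kappa(h)+n\le(\deg h+n)/p$. It follows that
\[
\kappa(g^{-a}R)\subseteq g^{-\lceil a/p\rceil}R\quad\mbox{and}\quad\deg\kappa(\phi)+n\le(\deg\phi+n)/p\quad\mbox{for all }\phi\in R_g.
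\]
Since degrees are integers, $R_g[1,-n]$ is a nucleus of $R_g$. This proves the first claim.

Finally, $\kappa(X^\alpha/g)=\kappa(X^\alpha g^{p-1})/g$. In terms of coordinate vectors, this says that $\kappa(v)^{[p]}=Bv$ for $v\in V(M')$. By induction, $\kappa^N(v)^{[p^N]}=B^{[p^{N-1}]}\cdots B^{[p]}Bv$. So $V(M')\lra\Phi(M')$ has the same kernel as $B^{[p^{N-1}]}\cdots B^{[p]}B$. As $V(M)\lra\Phi(M)$ is surjective, \eqref{rankp} follows.
\end{proof}

\begin{cor}
In characteristic $p$, we have $\lambda_{i,j}(A)\le\binom ni\binom r{n-j}\binom{i+(n-j)d}{n}$ for $0\le i,j\le n$.
\end{cor}

\begin{proof}
We may take $\K$ perfect. By the proof of \ref{five}, $\lambda_{i,j}(A)$ is the dimension of a subquotient of $V(C^{i,n-j})$, and $\dim R_g[1,-n]=\binom{\deg g}{n}$.
\end{proof}

The matrices $B(M)$ can be found without expanding any $g^{p-1}$. The argument is a special case of Harvey's deformation recurrence \cite{Har}; we include it because we need it over an arbitrary field.

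\begin{lem}\label{harvey}
If $g\in R$ has degree $m$, then any specified coefficient of $g^{p-1}$ can be calculated with $p^{1/2}(\log p)^{O(1)}(m+2)^{O(n)}$ operations in $\K$.
\end{lem}

\begin{proof}
Choose $e\in\{m,m+1\}$ not divisible by $p$, and let $G:=X_0^eg(X_1/X_0,\ldots,X_n/X_0)$. Write $H[\mu]$ for the coefficient of $X^\mu$ in a polynomial $H$; it is zero if $\mu\in\Z^{n+1}$ has a negative component. Put
\[
H_l:=(X_0^e+\cdots+X_n^e)^{p-1-l}G^l\qquad(0\le l\le p-1).
\]
We require $H_{p-1}[\mu]$ for a given $\mu$. With $\theta_k:=X_k\,\partial/\partial X_k$, the product rule gives
\[
(l+1)eX_k^eH_{l+1}=(l+1)\theta_k(G)H_l-\theta_k(GH_l)\qquad(0\le l\le p-2).
\]
Let $\nu:=\mu+e\one$ and $W:=\{t\in\nn^{n+1}:|t|=(n+1)e\}$, so that $|W|=(m+2)^{O(n)}$. Each $t\in W$ has a component $t_k\ge e$; let $t'$ be obtained from $t$ by subtracting $e$ from that component. Comparison of the coefficients of $X^{\nu-t'}$ yields
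\[
(l+1)eH_{l+1}[\nu-t]=\sum_{|\gamma|=e}G[\gamma]\big((l+1)\gamma_k-\nu_k+t'_k\big)H_l[\nu-(t'+\gamma)],
\]
and $t'+\gamma\in W$. Thus the vectors $c_l:=(H_l[\nu-t])_{t\in W}$ satisfy $(l+1)ec_{l+1}=Q(l)c_l$, for an explicit matrix $Q(z)$ with entries of degree at most $1$ in $\K[z]$. Since $(p-1)!\,e^{p-1}=-1$ in $\K$,
\[
c_{p-1}=-Q(p-2)\cdots Q(1)Q(0)c_0 .
\]
The required coefficient is the entry of $c_{p-1}$ with $t=e\one$.

This product can be calculated with $p^{1/2}(\log p)^{O(1)}|W|^{O(1)}$ operations by the standard method (see \cite{BGS}): take $s:=\lfloor\sqrt p\rfloor$, form $Q(z+s-1)\cdots Q(z)$ by fast multiplication, and evaluate it at $z=0,s,2s,\ldots$ by fast multipoint evaluation. The non-zero entries of $c_0$ are multinomial coefficients $(p-1)!/(k_0!\cdots k_n!)$, and the factorials can be found by the same method.
\end{proof}

\section{\bf Exact rational forms have primitives with poles of small order}
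\label{pole}

\begin{ntn}\label{polentn}
In this section, $D$ is a non-zero effective divisor on $\PP:=\PP^n_{\C}$, not necessarily reduced, and $U$ is its complement. Let
\[
\omega=\sum_ks_k\frac{\dd y_k}{y_k},\qquad\nabla:=\dd+\omega\wedge,
\]
where the $y_k$ are finitely many invertible regular functions on $U$, and the $s_k\in\C$ are such that $\sum_k\Z s_k$ contains no non-zero integer. The case $\omega=0$ is allowed. We write $H^q(U,\nabla)$ for the cohomology of the complex of algebraic forms on $U$ with differential $\nabla$. Sheaves and their cohomology are taken in the analytic topology.

By Hironaka's theorem, there is a smooth projective variety $Y$ with a birational morphism $\pi:Y\lra\PP$, which is an isomorphism over $U$, such that the support $\Sigma$ of $D':=\pi^*D$ has simple normal crossings. Since $\omega$ is a section of $\Omega^1_{\PP}(D)$, for each integer $a\ge1$ there are complexes $\mathcal P_a$, $\mathcal P'_a$ and $\mathcal L_a$, with differential $\nabla$, whose terms are
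\[
\mathcal P_a^k:=\Omega^k_{\PP}\big((a+k)D\big),\qquad
\mathcal P_a^{\prime\,k}:=\Omega^k_Y\big((a+k)D'\big),\qquad
\mathcal L_a^k:=\Omega^k_Y(\log\Sigma)(aD').
\]
For $k\ge1$ we have $\Omega^k_Y(\log\Sigma)\subseteq\Omega^k_Y(\Sigma)\subseteq\Omega^k_Y(kD')$. Hence $\mathcal L_a$ is a subcomplex of $\mathcal P'_a$.
\end{ntn}

\begin{rmd}\label{deligne}
We shall use two standard results.
\begin{enumerate}
\item By Bott's formula, $H^l(\PP,\Omega^k_{\PP}(m))=0$ for $l,m>0$. Hence $\HH^q(\PP,\mathcal P_a)=H^q(\Gamma(\PP,\mathcal P_a))$. By GAGA, these global sections are algebraic.
\item The connection $\nabla$ is regular, and so $H^q(U,\nabla)$ agrees with its analytic counterpart. Moreover, the logarithmic de Rham complex of an extension of the connection to $Y$ computes this cohomology, provided that no eigenvalue of a residue is a positive integer: see Deligne \cite[II.3.13, II.6.2 and II.6.10]{Del}. The residue of $\nabla$ on $\mathcal O_Y(aD')$ along a component $\Sigma_1$ of $\Sigma$ is $-a\ord_{\Sigma_1}D'+\sum_ks_k\ord_{\Sigma_1}y_k$, which is not a positive integer. Thus restriction to $U$ gives an isomorphism $\HH^q(Y,\mathcal L_a)\cong H^q(U,\nabla)$.
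\end{enumerate}
\end{rmd}

The use of currents to split a pull-back in cohomology is classical; see Wells \cite{Wel}. The point of the next lemma is that it respects the pole orders in $\mathcal P_a$, however singular $D$ may be.

\begin{lem}\label{trace}
There is a map $\pi_*:\HH^q(Y,\mathcal P'_a)\lra\HH^q(\PP,\mathcal P_a)$ which commutes with restriction to $U$ and satisfies $\pi_*\pi^*=\Id$.
\end{lem}

\begin{proof}
Let $\mathcal A^{k,l}$ and $\mathcal B^{k,l}$ be the sheaves of smooth forms and of currents, respectively, of type $(k,l)$ on $\PP$ with values in the line bundle $\mathcal O((a+k)D)$. If $u$ is a local equation for $D$ and $m:=a+k$, then a local section of either is uniquely of the form $u^{-m}\otimes\alpha$, where $\alpha$ is an ordinary form or current. (Here $u^{-m}$ is a local generator of the line bundle: no current is being divided by $u$.) Define
\begin{align*}
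\dd'(u^{-m}\otimes\alpha)&:=u^{-m-1}\otimes\big(u\,\partial\alpha+(u\omega-m\,\dd u)\wedge\alpha\big),\\
\dd''(u^{-m}\otimes\alpha)&:=u^{-m}\otimes\overline\partial\alpha.
\end{align*}
As $u\omega$ is holomorphic, these are differential operators with smooth coefficients. On $U$ they are $\partial+\omega\wedge$ and $\overline\partial$. The assertions that they do not depend on $u$, have square zero and anticommute are identities between such operators. They hold on the dense set $U$, hence everywhere, and hence also on currents. So $\mathcal A^{\bullet,\bullet}\subseteq\mathcal B^{\bullet,\bullet}$ are double complexes.

By the Dolbeault--Grothendieck Lemma, both $\mathcal A^{k,\bullet}$ and $\mathcal B^{k,\bullet}$ are fine resolutions of $\mathcal P_a^k$. Therefore the total complexes of their global sections both compute $\HH^\bullet(\PP,\mathcal P_a)$, and the inclusion of one in the other induces the identity. The same construction applies to $\mathcal P'_a$, with the local equations $\pi^*u$.

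Pull-back of smooth forms is a map of double complexes, and it induces $\pi^*$. For currents, put
\[
\pi_*\big((\pi^*u)^{-m}\otimes\alpha\big):=u^{-m}\otimes\pi_*\alpha .
\]
Since $\pi$ is a proper holomorphic map between manifolds of equal dimension, push-forward of currents preserves type, commutes with $\partial$ and $\overline\partial$, and satisfies $\pi_*(\pi^*\beta\wedge\alpha)=\beta\wedge\pi_*\alpha$ for smooth $\beta$. Hence our $\pi_*$ is independent of $u$ and commutes with $\dd'$ and $\dd''$. It is the identity over $U$. Finally, $\pi_*\pi^*\alpha=\alpha$ for every smooth form $\alpha$, because $\pi$ is an isomorphism outside sets of measure zero.
\end{proof}

\begin{thm}\label{bound}
Let the notation be as in\/ {\rm\ref{polentn}}.
\begin{enumerate}
\item Every class in $H^q(U,\nabla)$ is represented by a section of $\Omega^q_{\PP}((q+1)D)$.
\item Let $a,q\ge1$. If $\eta\in\Gamma(\PP,\Omega^q_{\PP}(aD))$ is $\nabla$-exact on $U$, then $\eta=\nabla\xi$ for some $\xi\in\Gamma\big(\PP,\Omega^{q-1}_{\PP}((a+q-1)D)\big)$.
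\end{enumerate}
\end{thm}

\begin{note}
For $\omega=0$, a sharper form of (i) is in \cite{DD}. The new statement is (ii).
\end{note}

\begin{proof}
(i) By \ref{deligne}(ii), the class comes from $\HH^q(Y,\mathcal L_1)$, and so from $\HH^q(Y,\mathcal P'_1)$. By \ref{trace}, it comes from $\HH^q(\PP,\mathcal P_1)$. Now use \ref{deligne}(i).

(ii) The form $\eta$ is a closed section of $\mathcal P_a^q$, and so has a class $[\eta]\in\HH^q(\PP,\mathcal P_a)$. Its pull-back is a closed section of $\Omega^q_Y(aD')\subseteq\mathcal L_a^q$. The class of that section in $\HH^q(Y,\mathcal L_a)$ restricts to zero on $U$, and so is zero by \ref{deligne}(ii). Its image in $\HH^q(Y,\mathcal P'_a)$ is $\pi^*[\eta]$. Therefore $[\eta]=\pi_*\pi^*[\eta]=0$. By \ref{deligne}(i), $\eta=\nabla\xi$ for a global section $\xi$ of $\mathcal P_a^{q-1}$.
\end{proof}

For $q=n$ and $\omega=0$, this is the bound conjectured by Dimca. We record it in the language of \cite{Lai}.

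\begin{cor}\label{dimca}
Let $f\in S:=\C[X_0,\ldots,X_n]$ be homogeneous of degree $e\ge1$, let $a\ge1$, and let $\phi\in f^{-a}S$ be homogeneous of degree $-n-1$. If $\phi\in\sum_k\partial_kS_f$, where $\partial_k:=\partial/\partial X_k$, then $\phi\in\sum_k\partial_k\big(f^{-(a+n-1)}S\big)$.
\end{cor}

\begin{note}
An example in \cite[\S1.2]{Lai} shows that the exponent cannot be lowered when $n=a=2$.
\end{note}

\begin{proof}
Let $D$ be the divisor of $f$. Give $X_k$ and $\dd X_k$ degree $1$, and let $\Delta$ be contraction with the Euler vector field. The forms on $U$ are the forms of degree $0$ over $S_f$ which are killed by $\Delta$, and $\dd\Delta+\Delta\dd=0$ in degree $0$. By hypothesis, $\sigma:=\phi\,\dd X_0\wedge\cdots\wedge\dd X_n$ equals $\dd\tau$ for some $\tau$ of degree $0$. Thus $\Delta\sigma=-\dd\Delta\tau$ is exact on $U$. By \ref{bound}(ii), $\Delta\sigma=\dd\xi$, where $\xi=\beta/f^m$ with $\beta$ polynomial and $m:=a+n-1$.

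Let $\theta:=\dd f/(ef)$. Since $\Delta\theta=1$ and $\theta\wedge\sigma=0$, we have $\sigma=\theta\wedge\Delta\sigma=-\dd(\theta\wedge\xi)$. Finally, $me\,\theta\wedge\xi=f^{-m}\dd\beta-\Delta\sigma$ has coefficients in $f^{-m}S$.
\end{proof}

\section{\bf A counting functor in characteristic zero}
\label{char0}

\begin{ntn}\label{ntn0}
In this section, $\K=\C$. Put $y_k:=1+X_k$ and $y:=y_1\cdots y_n$. The torus $\TT:=\Spec R_y$ contains the origin, and the inclusion $\iota:\TT\lra\PP$ is an affine open immersion.

Let $\zeta$ be a root of $z^{n+1}-2$. By Eisenstein's criterion, $1,\zeta,\ldots,\zeta^n$ are linearly independent over $\Q$. Hence $\omega_\zeta:=\sum_{k=1}^n\zeta^k\,\dd y_k/y_k$ satisfies the condition in \ref{polentn}. For a module $M$ over the Weyl algebra $R\langle\partial_1,\ldots,\partial_n\rangle$, let $H^q_\zeta(M)$ be the cohomology of $(\Omega^\bullet_R\otimes_RM_y,\ \dd+\omega_\zeta\wedge)$, and set
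\[
\Phi(M):=\bigoplus_{\zeta^{n+1}=2}H^n_\zeta(M).
\]
With $\Lambda:=\K[z]/(z^{n+1}-2)$ and $\nabla_k:=\partial_k+z^k/y_k$, the Chinese Remainder Theorem gives a description which involves no irrational numbers:
\[
\Phi(M)=(\Lambda\otimes_{\K}M_y)\Big/\sum_{k=1}^n\nabla_k(\Lambda\otimes_{\K}M_y).
\]
\end{ntn}

\begin{rmd}\label{RH}
We need the following facts about perverse sheaves.
\begin{enumerate}
\item For regular holonomic $M$, let $\mathcal F_\zeta(M)$ be the analytic de Rham complex on $\TT$, shifted by $n$, of the twist of $M_y$ by $\omega_\zeta$. This twist is regular holonomic. By the Riemann--Hilbert correspondence \cite[Theorems 7.1.1 and 7.2.5]{HTT}, $\mathcal F_\zeta$ is an exact functor to perverse sheaves, and the de Rham functor commutes with direct images. In particular, $\HH^l(\TT,\mathcal F_\zeta(M))=H^{n+l}_\zeta(M)$.
\item Since $\iota$ is an affine open immersion, $\iota_!$ and $R\iota_*$ are exact functors on perverse sheaves. Since $\TT$ is affine, a perverse sheaf $\mathcal F$ on $\TT$ has $\HH^l(\TT,\mathcal F)=0$ for $l>0$ and $\HH^l_c(\TT,\mathcal F)=0$ for $l<0$. See \cite[4.1.1--4.1.3]{BBD}.
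\end{enumerate}
\end{rmd}

The idea of the next proof is that of \cite{GL}; we need to know that our particular exponents are general enough.

\begin{prop}\label{phi0}
Let $\mathcal C$ be the category of regular holonomic modules $M$ for which $\iota_!\mathcal F_\zeta(M)\lra R\iota_*\mathcal F_\zeta(M)$ is an isomorphism for every $\zeta$. Then $\Phi$ is a counting functor of weight $n+1$ on $\mathcal C$.
\end{prop}

\begin{proof}
The map in the statement is a natural transformation between exact functors. So $\mathcal C$ is closed under finite sums, kernels and cokernels. For $M$ in $\mathcal C$, the groups $\HH^l_c(\TT,\mathcal F_\zeta(M))$ and $\HH^l(\TT,\mathcal F_\zeta(M))$ coincide, and so vanish for $l\ne0$. Therefore $\Phi$ is exact on $\mathcal C$. Its values are finite-dimensional, as the sheaves are constructible.

We next show that the regular holonomic module $R_g$ belongs to $\mathcal C$. Use \ref{polentn} with $U:=\Spec R_{gy}$ and $\omega=\omega_\zeta$. Let $\mathcal V$ be the local system of horizontal sections of $\nabla$ on $U$, and let $\iota':U\lra Y$ be the inclusion. By \ref{RH}(i),
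\[
R\iota_*\mathcal F_\zeta(R_g)=R\pi_*R\iota'_*\mathcal V[n].
\]
We must show that this has zero stalks outside $\TT$. By proper base change, it is enough to show that $R\iota'_*\mathcal V$ has zero stalk at each point $x$ of $\pi^{-1}(\PP\setminus\TT)$. The latter set is a union of components of $\Sigma$; let $\Sigma_1$ be one of them which contains $x$. The integers $m_k:=\ord_{\Sigma_1}y_k$ are not all zero, for otherwise the generic point of $\Sigma_1$ would map into $\TT$. Thus $\sum_km_k\zeta^k\notin\Z$, and the monodromy of $\mathcal V$ around $\Sigma_1$ is not $1$. The point $x$ has a basis of neighbourhoods which meet $U$ in products of discs and punctured discs. A non-trivial local system of rank one on a punctured disc has no cohomology. By the K\"unneth formula, the stalk is zero.

Lastly, suppose that $M$ in $\mathcal C$ has underlying $R$-module $E^\lambda$. By Kashiwara's equivalence \cite[Theorem 1.6.1]{HTT}, $M$ is a direct sum of copies of $E$ as a module over the Weyl algebra. Comparison of socles shows that there are $\lambda$ copies. As $\mathcal F_\zeta(E)$ is a skyscraper sheaf of rank one, $\dim\Phi(M)=(n+1)\lambda$.
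\end{proof}

\begin{ntn}\label{VW}
For an elementary module $M=\bigoplus_uR_{g_u}$, we now set
\[
V(M):=\bigoplus_u\Lambda\otimes R_{g_uy}[n+1,0],\qquad
W(M):=\bigoplus_u\sum_{k=1}^n\nabla_k\big(\Lambda\otimes R_{g_uy}[2n,n+1]\big).
\]
Both are subspaces of $\bigoplus_u\Lambda\otimes R_{g_uy}[2n+1,n]$, and both have explicit spanning sets.
\end{ntn}

\begin{thm}\label{eff0}
For every elementary map $\varphi:M\lra M'$, extended in the natural way to $\Lambda\otimes M_y$,
\begin{equation}\label{rank0}
\rho(\varphi)=\dim_{\K}\big(\varphi(V(M))+W(M')\big)-\dim_{\K}W(M').
\end{equation}
\end{thm}

\begin{proof}
We have $\varphi(V(M))\subseteq V(M')$. It is therefore enough to show, for every elementary $M$, that $V(M)\lra\Phi(M)$ is surjective with kernel $V(M)\cap W(M)$. We may assume that $M=R_g$ and treat one root $\zeta$ at a time.

Let $h:=gy$ and $e:=\deg h+1$, and let $D$ be the divisor of $X_0^eh(X_1/X_0,\ldots,X_n/X_0)$. Its complement is $U=\Spec R_h$, so that $H^n_\zeta(R_g)=H^n(U,\nabla)$. The sections of $\Omega^n_{\PP}(aD)$ are the forms $bh^{-a}\,\dd X_1\wedge\cdots\wedge\dd X_n$ with $b\in R$ and $\deg b\le ae-n-1$. For $a=n+1$, their coefficients make up exactly $R_h[n+1,0]$. Surjectivity now follows from \ref{bound}(i).

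If such a form is exact, then by \ref{bound}(ii) it has a primitive which is a section of $\Omega^{n-1}_{\PP}(2nD)$. The coefficients of such a section have the form $bh^{-2n}$ with $\deg b\le2ne-(n-1)$, and so lie in $R_h[2n,n+1]$. Hence the kernel is contained in $W(M)$. Conversely, $W(M)$ maps to zero in $\Phi(M)$ by definition.
\end{proof}

\section{\bf Lyubeznik numbers}
\label{Lnos}

We return to the arbitrary field $\K$ of \ref{ntn}.

\begin{disc}\label{alg}
The algorithm for $\lambda_{i,j}(A)$, where $0\le i,j\le n$, is as follows.
\begin{enumerate}
\item Write down the five elementary maps which appear in \ref{five}.
\item If $\K$ has characteristic $p$, put $w:=1$. Find the matrices $B$ by means of \ref{harvey}, and evaluate the right-hand side of \eqref{rankp} for each of the five maps.
\item If $\K$ has characteristic $0$, put $w:=n+1$. Form the spaces of \ref{VW} over $\K$, and evaluate the right-hand side of \eqref{rank0} for each of the five maps.
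\item Combine the five integers as in \ref{five}, and divide by $w$.
\end{enumerate}
\end{disc}

\begin{thm}\label{main}
Let $\K$ be any field, let $\fb$ be an ideal of $\K[X_1,\ldots,X_n]$ given by $r$ generators of degree at most $d$, where $d\ge2$, and let $\fp\supseteq\fb$ be a prime ideal. From the generators, and the images of the $X_k$ in the residue field $\mathbb L$ of $\fp$, all the Lyubeznik numbers of $R_{\fp}/\fb R_{\fp}$ can be calculated deterministically with
\begin{enumerate}
\item $(nrd)^{O(n)}$ operations in $\mathbb L$, if $\K$ has characteristic $0$;
\item $p^{1/2}(\log p)^{O(1)}(nrd)^{O(n)}$ operations in $\mathbb L$, if $\K$ has characteristic $p$.
\end{enumerate}
\end{thm}

\begin{proof}
By \ref{point} and a translation of the variables, we may assume that we are in the situation of \ref{ntn}. We use \ref{alg}.

All the matrices have entries in the subfield $\K_0$ generated by the coefficients of the $f_t$. Neither their ranks nor, by \ref{inj}, the Lyubeznik numbers are changed by a field extension. Now $\K_0$ can be embedded in a perfect field of characteristic $p$ or in $\C$. So the algorithm is correct, by \ref{five}, \ref{phip}, \ref{phi0} and \ref{eff0}.

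Only sets $T$ with $|T|\le n+1$ occur in \ref{five}. Each elementary module therefore has at most $2^{n+1}(r+1)^{n+1}$ summands $R_g$, and $\deg g\le n+(n+1)d$ for each of them. Each space $R_g[a,b]$ or $R_{gy}[a,b]$ which we use has numerators of degree $O(n^2d)$, and so has dimension $(nd)^{O(n)}$. Thus all the matrices have $(nrd)^{O(n)}$ rows and columns. The matrices $B$ are covered by \ref{harvey}, and the others are found by multiplying and differentiating polynomials of degree $O(n^2d)$. In \eqref{rankp} there are $(nrd)^{O(n)}$ factors, and each $B^{[p^k]}$ is obtained from the preceding one with $O(\log p)$ operations per entry. The ranks are found by Gaussian elimination.
\end{proof}

In the next theorem, $\K$ is $\Q$ or a finite field $\mathbb F_p[t]/(\mu)$. The input consists of $n$ and $d$ in unary, of $p$ and $\mu$ in binary where appropriate, and of the lists of terms of $f_1,\ldots,f_r$. For the lower bound we embed a configuration graph in projective space, as Scheiblechner \cite{S07} did over $\C$.

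\begin{thm}\label{pspace}
Let $A$ be as in\/ {\rm\ref{ntn}}.
\begin{enumerate}
\item The Lyubeznik numbers of $A$ can be calculated in space polynomial in the length of the input.
\item Over $\Q$, and over each fixed finite field, it is {\rm PSPACE}-hard to decide whether $\lambda_{2,2}(A)=1$, even when $\dim A=2$ and the $f_t$ are homogeneous of degree at most $4$.
\end{enumerate}
Consequently, over each of these fields, the problem of deciding whether $\lambda_{i,j}(A)$ has a given value is {\rm PSPACE}-complete.
\end{thm}

\begin{proof}
(i) Over $\Q$, first clear the denominators of the $f_t$, so that the matrices of \ref{alg} have integer entries of polynomial length. In all cases, their rows and columns are indexed by strings of polynomial length. We do not store the matrices, but calculate an entry whenever it is needed.

A coefficient of a product of two polynomials is a sum over exponent vectors, and an entry of a product of two matrices is a sum over an index. So a product of at most exponentially many factors can be evaluated, one coefficient or entry at a time, by recursive halving. The recursion has polynomial depth, and each level stores a bounded number of indices and scalars of polynomial length. This applies to the products of the $X_k$, $y_k$ and $f_t$, to the powers $g^{p-1}$, and to the product in \eqref{rankp}. Thus each entry is available in polynomial space.

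By Mulmuley's theorem \cite{Mul}, the rank of an $N\times N$ matrix over any field is calculated by a uniform circuit of field operations which has size $N^{O(1)}$ and depth $O(\log^2N)$. For us $\log N$ is polynomially bounded, so that, over a finite field, depth-first evaluation of the circuit takes polynomial space. Over $\Q$, a non-zero minor has at most exponentially many digits, and so is not divisible by some prime whose length is below a fixed polynomial bound. The rank is then the maximum of the ranks modulo all such primes.

(ii) Fix a deterministic machine which decides a given language in polynomial space. We may assume that it has a single accepting configuration $c_+$, and that halting configurations are fixed by the transition function $\nu$. For a given input word, encode configurations by bit strings of a fixed polynomial length, and let $\nu$ fix the strings which encode no configuration. Let $c_0$ be the initial configuration, and let $\tau=2^k-1$ bound the running time, with $k$ polynomially bounded. For $0\le t\le\tau$, define
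\[
\sigma(c,t):=\begin{cases}(\nu(c),t+1)&\mbox{if }t<\tau,\\(c_+,\tau)&\mbox{if }t=\tau\mbox{ and }c=c_+,\\(c_0,0)&\mbox{otherwise.}\end{cases}
\]
We regard $\sigma$ as a map $\{0,1\}^m\lra\{0,1\}^m$. Let $G$ be the graph which joins each $v$ to $\sigma(v)$. Every orbit reaches $(c_0,0)$ or the fixed point $(c_+,\tau)$, and the vertices whose orbits reach the fixed point form a connected component. Therefore $G$ is connected if and only if the word is accepted.

In polynomial time we can construct a circuit of NAND gates for $\sigma$, with wires $1,\ldots,N$, inputs $1,\ldots,m$ and outputs $o(1),\ldots,o(m)$. Let $\fc\subseteq\K[X_0,\ldots,X_N,Y_0,\ldots,Y_m]$ be generated by
\begin{gather*}
X_k^2-X_0X_k\quad(1\le k\le N),\qquad Y_k^2-Y_0Y_k\quad(1\le k\le m),\\
X_0X_c-X_0^2+X_aX_b\quad\mbox{for each gate with inputs $a,b$ and output $c$},\\
(X_0Y_k-Y_0X_k)(X_0Y_l-Y_0X_{o(l)})\quad(1\le k,l\le m).
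\end{gather*}
We find its zeros over $\overline{\K}$. For $v\in\{0,1\}^m$, let $x_v$ be the vector consisting of $1$ followed by the values of the wires on input $v$. The quadrics define the set of all points $(\alpha x_v,\beta(1,v'))$ with $v,v'\in\{0,1\}^m$ and $\alpha,\beta\in\overline{\K}$. At such a point, the quartics take the values $\alpha^2\beta^2(v'_k-v_k)(v'_l-\sigma(v)_l)$. These all vanish if and only if $\alpha\beta=0$ or $v'\in\{v,\sigma(v)\}$.

The projective variety of $\fc$ is therefore the union of the lines $L_{v,v'}$ through $(x_v,0)$ and $(0,(1,v'))$, for $v'\in\{v,\sigma(v)\}$. Two of these lines meet exactly when they have the same first index or the same second index. So this curve has as many connected components as $G$. By Zhang's theorem on the highest Lyubeznik number \cite[Theorem 2.7]{Z07}, the number $\lambda_{2,2}$ of the cone over a projective curve over $\overline{\K}$ is the number of connected components of the graph whose vertices are the one-dimensional irreducible components, joined when they meet. Hence $\lambda_{2,2}(A)=1$ if and only if the word is accepted.
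\end{proof}

Theorems \ref{bound} and \ref{main} also have a topological consequence.

\begin{cor}\label{betti}
Let $Z\subseteq\PP^n_{\C}$ be defined by non-constant homogeneous polynomials $f_1,\ldots,f_r$ of degree at most $d$, where $d\ge2$. All the Betti numbers $b_k(Z)$ can be calculated deterministically with $(nrd)^{O(n)}$ operations in the field generated by the coefficients. If the coefficients are rational, then the $b_k(Z)$ can be calculated in polynomial space.
\end{cor}

\begin{proof}
We first find $\dim Z+1$, as the largest $i$ such that $\lambda_{i,i}\ne0$ at the vertex of the cone over $Z$. The map $H^k(\PP,\C)\lra H^k(Z,\C)$ is injective for $k\le2\dim Z+1$. The exact sequence of the pair and Poincar\'e duality therefore give
\[
b_k(Z)=b_k(\PP)+b_{2n-1-k}(\PP\setminus Z)\qquad(0\le k\le2\dim Z).
\]
By Grothendieck's comparison theorem, the cohomology of $\PP\setminus Z$ is that of the total algebraic \v Cech--de Rham complex $K$ of the covering by the sets $\{f_t\ne0\}$. For $a\ge1$, let $K_a$ be the subcomplex obtained by using, on each set $\{f_T\ne0\}$, only the global sections of the complex $\mathcal P_a$ for the divisor of $f_T$ and $\omega=0$.

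Let $\eta$ be a $q$-form on one of these sets with $\dd\eta\in\Gamma(\mathcal P_a^{q+1})$. If $q<n$, then \ref{bound}(ii) gives $\dd\eta=\dd\eta'$, where $\eta'$ has pole order at most $a+2q+1\le a+n+q$. If $q=n$, take $\eta':=0$. On applying \ref{bound}(i) to $\eta-\eta'$, we see that $\eta$ is the sum of an exact form and an element of $\Gamma(\mathcal P^q_{a+n})$.

A cocycle of degree $k$ in $K/K_a$ has components in \v Cech degrees $0,\ldots,k$. By the last paragraph, its lowest component can be removed by subtracting a coboundary and passing to $K/K_{a+n}$. Repeat this, and put $c:=n(2n+1)$. We find that
\[
H^k(K/K_a)\lra H^k(K/K_{a+c})\quad\mbox{is zero for all }k\le2n\mbox{ and }a\ge1.
\]
The case $a=1$ shows that $H^k(K_{1+c})\lra H^k(K)$ is surjective. The case $a=1+c$ shows that its kernel, which is the image of $H^{k-1}(K/K_{1+c})$, maps to zero in $H^k(K_{1+2c})$. Therefore
\[
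b_k(\PP\setminus Z)=\rank\big(H^k(K_{1+c})\lra H^k(K_{1+2c})\big)\qquad(k\le2n).
\]
Only sets with $|T|\le2n+2$, and poles of order $O(n^2)$, occur here. For $m>0$, the space $\Gamma(\Omega^q_{\PP}(m))$ is spanned by the Euler contractions of the monomial $(q+1)$-forms of degree $m$. So, as in \eqref{induced}, the rank is determined by the ranks of three explicit matrices of size $(nrd)^{O(n)}$. The space bound follows as in \ref{pspace}(i).
\end{proof}

We end with two examples.

\begin{ex}
Let $\K$ be perfect of characteristic $p$. Every Laurent monomial other than $1/(X_1\cdots X_n)$ is killed by a power of $\kappa$, and that one is fixed. Hence, for a monomial $g$, the space $\Phi(R_g)$ is $\K$ if every variable divides $g$, and is zero otherwise.

Take $n=4$ and $\fc=(X_1X_2,X_2X_3,X_3X_4,X_4X_1)$. The summand of $\Phi(C^{a,\bullet})$ indexed by $I$ is, up to a shift by one, the cochain complex of the simplex on the four generators relative to the subcomplex of those $T$ for which some variable does not divide $X_If_T$. This subcomplex is a circle when $I=\emptyset$ and a path when $|I|=1$. Thus $\Phi(C^{0,\bullet})$ has one-dimensional cohomology, in degree $3$, and $\Phi(C^{1,\bullet})$ is exact. So $\lambda_{0,1}(A)=1$, in agreement with the table calculated in characteristic $2$ in \cite[\S6]{KS}.
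\end{ex}

\begin{ex}
We have not obtained a running time which is polynomial in $\log p$, and this example indicates the difficulty. Let $C$ be a smooth plane curve of degree $d$ over $\mathbb F_p$, and let $A$ be the local ring at the vertex of the cone over the Segre embedding of $C\times\PP^1$ in $\PP^5$. Up to radical, its ideal has five generators, of degree at most $\max\{2,d\}$, in six variables. It follows from the \'etale description of Lyubeznik numbers of isolated singularities \cite{BBo} that $\lambda_{0,2}(A)$ is the $p$-rank of $C$. Removal of the factor $p^{1/2}$ from \ref{main}(ii) would therefore give an algorithm for the $p$-rank of a smooth plane curve whose running time is polynomial in both $d$ and $\log p$. We know of no such algorithm.
\end{ex}

\end{document}
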